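# A near-quadratic Excluded Grid Theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that treewidth $g^2\log^{O(1)}g$ forces a $g\times g$ grid minor, and that the minor can be found in randomized polynomial time. The best previous bound was $g^6\log^{O(1)}g$. The exponent 2 is optimal by the $\Omega(g^2\log g)$ lower bound of Robertson, Seymour and Thomas.

## 1. Introduction

Let $f(g)$ be the least integer such that every graph of treewidth at least $f(g)$ has the $g\times g$ grid as a minor. Robertson and Seymour [19] proved that $f(g)$ is finite. Robertson, Seymour and Thomas [20] proved $\Omega(g^2\log g)\le f(g)\le 2^{O(g^5)}$ and suggested that the lower bound might be the truth. Demaine, Hajiaghayi and Kawarabayashi [7] conjectured instead that $f(g)=\Theta(g^3)$.

While no polynomial bound was known, Reed and Wood [18] introduced *grid-like minors* as a substitute for grids. They showed that treewidth $O(g^4\sqrt{\log g})$ forces one of order $g$. Kreutzer and Tazari [11] made this algorithmic, and constructed *perfect brambles* of order $g$ from treewidth $O(g^5)$. Bounds $f(g)\le g^{e}\log^{O(1)}g$ for grids themselves came later.

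| Exponent $e$ | Source |
|---|---|
| 98 | Chekuri and Chuzhoy [3], with a randomized polynomial-time algorithm |
| 36, then 19 | Chuzhoy [5] |
| 9 | Chuzhoy and Tan [6] |
| 8 | Bonnet et al. [1] |
| 6 | Hajiaghayi [8] (November 2026), with a randomized polynomial-time algorithm |

We determine the exponent.

**Theorem 1.** *There is an absolute constant $c$ such that every graph of treewidth $\tau\ge2$ has a square grid minor of side $\Omega(\sqrt\tau/\log^c\tau)$. Hence*
$$\Omega(g^2\log g)\ \le\ f(g)\ \le\ g^2\log^{O(1)}g .$$
*A randomized polynomial-time algorithm finds such a minor with constant probability.*

This confirms the prediction of [20] up to a polylogarithmic factor and disproves the $\Theta(g^3)$ conjecture. The constant $c$ is large, and the exact power of the logarithm remains open.

There are two immediate consequences. A planar graph on $n$ vertices is a minor of a grid of side $O(n)$ [20], so excluding it bounds the treewidth by $n^2\log^{O(1)}n$. Also, a grid minor contains a subdivided wall, whose horizontal and vertical paths give a grid-like minor and a perfect bramble. So treewidth $g^2\log^{O(1)}g$ suffices to construct both structures with order $g$.

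**Idea of the proof.** Ignore logarithms, and take two disjoint well-linked regions joined by $k\approx g^2$ edges. We show that at every scale $s$, each region has one of two properties.

- It contains $(g/s)^2$ disjoint $s\times s$ grids whose perimeters are linked to the other region.
- It can route any pairing of some $k/s$ of the joining edges by vertex-disjoint paths.

The small grids have total perimeter about $g^2/s\approx k/s$. So at the first scale where the first property fails, one region can sew the small grids of the other into a $g\times g$ grid.

To prove this dichotomy we partition a region into well-linked clusters with about $s$ boundary edges each. A cluster either supplies a small grid or splits evenly into pairwise adjacent pieces. If the clusters of the first kind can be cut off cheaply, we cover the rest by small clique minors. A random colouring of their branch sets gives many vertex-disjoint subgraphs, each retaining the connectivity of the region up to a factor of about $s$.

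The clustering and the edge-deletion argument follow ideas of Chekuri and Chuzhoy [3, 5]. Lemma 8 adapts the separator argument of Plotkin, Rao and Smith [16]. Splitting a graph at random and then playing the cut-matching game is the method of Rao and Zhou [17].

## 2. Tools

Logarithms are to base 2. A vertex set is *connected* if it induces a connected subgraph, and two disjoint sets are *adjacent* if an edge joins them. We write $\delta(U)$ for the set of edges leaving $U$, and $e(A,B)$ for the number of edges between $A$ and $B$. A *separation* is a pair $(A,B)$ of sets covering the vertices, with no edge between $A\setminus B$ and $B\setminus A$.

A *strong path-of-sets system* of width $w$ and length $\ell$ consists of disjoint connected sets $S_1,\dots,S_\ell$, disjoint $w$-element sets $A_i,B_i\subseteq S_i$, and $w$ paths from $B_i$ to $A_{i+1}$ for each $i<\ell$. All these paths are disjoint, and their interiors avoid every $S_j$. Moreover, any two sets of equal size $p$, each contained in $A_i$ or in $B_i$, are joined by $p$ disjoint paths inside $S_i$.

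We use the following known results.

**(T1)** [2, Theorem 1.1] A graph of treewidth $\tau$ has a subcubic minor with $\tau^{O(1)}$ vertices and treewidth $\tau/\log^{O(1)}\tau$.

**(T2)** [3, Theorem 3.5] There is a constant $c_0$ such that, for $w,\ell\ge3$, every graph of treewidth $\tau\ge \max\{2,\,w(\ell\log\tau)^{c_0}\}$ contains a strong path-of-sets system of width $w$ and length $\ell$.

**(T3)** [3, Theorem 3.1 and Corollary 3.2, building on 13] Given such a system with $w\ge(16N+10)h$, where $N,h\ge2$, there is either an $N\times N$ grid minor or a family of $h$ disjoint paths with the following property. For every even $i$, any two of the paths are joined by a path in $S_i$ whose interior avoids all $h$ paths.

**(T4)** (Confluent flows [4].) Consider a connected graph with nonnegative vertex weights and a nonempty set $Z$ of sinks. Suppose all vertices can simultaneously send their weights to $Z$ so that the flow paths containing any one vertex carry at most $x$ in total. Then the vertices can be partitioned into connected sets, each containing exactly one sink and having weight at most $(1+\ln|Z|)x$.

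**(T5)** (Cut counting [9].) If every cut of an $n$-vertex weighted graph has weight at least $x>0$, then for each integer $j\ge1$ at most $n^{2j}$ cuts have weight at most $jx$.

**(T6)** (Cut-matching game [10].) Let $Y$ be a set of even size. In each round we choose a bisection of $Y$, and an adversary returns a perfect matching between its halves. We can ensure that after $O(\log^2|Y|)$ rounds the union of the matchings has edge expansion $\Omega(1)$.

**(T7)** If no set of fewer than $p$ edges separates two vertices of a set $Z$ in a multigraph, then there are $p$ trees containing $Z$ such that each edge lies in at most two of them. This is Kriesell's theorem for Eulerian graphs [12], applied after doubling every edge.

**(T8)** (Local lemma [15].) Let bad events be determined by independent random variables. Suppose that for each bad event, the probabilities of the bad events sharing a variable with it, itself included, sum to at most $1/4$. Then all bad events can be avoided.

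All of these except (T5) and (T7) are used in the algorithm, and they come with polynomial-time, possibly randomized, constructions. We also use the elementary *grouping fact*: nonnegative numbers with sum $x$, each at most $2x/3$, can be divided into two groups with sums at least $x/3$.

Throughout, $L$ is a sufficiently large even integer, and the constants in $O(\cdot)$ are absolute.

**Lemma 2.** *There is an integer $c_1\ge1$ such that, for $N,h\ge2$, every graph with at most $2^L$ vertices and treewidth at least $N(hL)^{c_1}$ has a $K_h$ minor or an $N\times N$ grid minor.*

*Proof.* Apply (T2) with $w=26Nh$ and $\ell=h^2$, and then (T3). In the second outcome of (T3), join each pair of paths in a different even-indexed set. This gives a $K_h$ minor. ∎

Call a set $W$ *$\theta$-linked* if it is connected and every partition $(A,B)$ of $W$ satisfies
$$e(A,B)\ge\theta\min\{|\delta(A)\cap\delta(W)|,\ |\delta(B)\cap\delta(W)|\}.$$
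Put $\alpha=L^{-3}$.

**Lemma 3.** *Let $W$ be $\theta$-linked, and let $\sigma:\delta(W)\to[-x,x]$ have sum zero. Place supply $\sigma(e)$ at the end of $e$ in $W$. These supplies and demands can be routed inside $W$ with edge congestion at most $x/\theta$.*

*Proof.* For a partition $(A,B)$ of $W$, the net supplies of $A$ and $B$ have the same absolute value, which is therefore at most $(x/\theta)e(A,B)$. Apply the max-flow min-cut theorem. ∎

**Lemma 4.** *In a multigraph with at most $2^L$ edges, every vertex set $U$ has a partition into $\alpha$-linked sets, each with at most $|\delta(U)|$ boundary edges, such that at most $|\delta(U)|/4$ edges join different parts.*

*Proof.* Let $\eta=1/(16L)\ge\alpha$. Suppose a current part has a partition into two nonempty sets, incident with $x_1\le x_2$ of its $x=x_1+x_2$ boundary edges and joined by $y\le\eta x_1$ edges. Then split it. The new parts have $x_1+y\le x/\sqrt2$ and $x_2+y\le x$ boundary edges. With $\Phi(x)=4\eta x\log x$ and $\Phi(0)=0$, we have for $x>0$
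$$y+\Phi(x_1+y)+\Phi(x_2+y)\le\Phi(x)+y(1+8\eta\log x)-2\eta x_1\le\Phi(x).$$
So at most $\Phi(|\delta(U)|)\le|\delta(U)|/4$ edges are cut in total. When no split is possible, all parts are $\alpha$-linked. ∎

## 3. Reduction to a dichotomy

Fix the constant $c_2=97c_1+4$. Take a graph of large treewidth $\tau$. Apply (T1), and then (T2) with $\ell=3$. This gives a system of width $k\ge\tau/\log^{O(1)}\tau$ in a subcubic minor. Keep only the subgraphs induced by $V_1=S_1$ and $V_2=S_2$ and the $k$ paths between them, and contract each of these paths to one edge.

The resulting minor $G$ has the following properties, for some $L=\Theta(\log\tau)$.

- $G$ is subcubic, with at most $2^L$ vertices and at most $2^L$ edges.
- The edges between $V_1$ and $V_2$ form a matching $T$ of size $k$.
- Both $V_1$ and $V_2$ are $1$-linked.

Let $g$ be the largest power of two with
$$k\ge L^{2c_2+248}g^2 .$$
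It suffices to find a $g\times g$ grid minor in $G$.

A *scale* is a power of two $s$ with $1\le s\le g$. At scale $s$ put
$$a=L^{c_2}s,\qquad d=L^4a,\qquad \lambda=L^{91}d,\qquad F_s=L^4\lambda(g/s)^2=L^{c_2+99}g^2/s .$$
The choice of $g$ gives
$$k\ge L^{244}d\qquad\text{and}\qquad \frac{k}{L^{144}d}\ge 2F_s. \tag{1}$$

Let $X\subseteq\delta(W)$. An *$s$-tile in $W$ rooted in $X$* is a model of the $s\times s$ grid in $G[W]$, together with $4s$ distinct edges of $X$ called its *roots*. There is one root for each side of the grid and each vertex on that side, and it is incident with the branch set of that vertex.

Let $V\in\{V_1,V_2\}$.

- $V$ is *$s$-rich* if, for every $T'\subseteq T$ with $|T'|\ge F_s$, there are $(g/s)^2$ disjoint $s$-tiles in $V$ rooted in $T'$.
- A set $T'\subseteq T$ is *routable in $V$* if, for every collection of disjoint pairs from $T'$, there are vertex-disjoint paths in $G[V]$ joining the ends in $V$ of the paired edges.

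**Proposition 5.** *For each $V\in\{V_1,V_2\}$ and each scale $s$, either $V$ is $s$-rich or some set of $2F_s$ edges of $T$ is routable in $V$.*

*Proof of the existence statement in Theorem 1.* If $V_1$ is $g$-rich, it contains the required grid. Otherwise let $s$ be the smallest scale at which at least one side is not $s$-rich, and rename the sides so that this side is $V_1$. By Proposition 5, a set $T'$ of size $2F_s$ is routable in $V_1$.

We claim that for some scale $s'$, the side $V_2$ contains $(g/s')^2$ disjoint $s'$-tiles rooted in $T'$. If $s>1$, take $s'=s/2$: the side $V_2$ is $s'$-rich and $|T'|=F_{s'}$. If $s=1$, take $s'=1$. Root a spanning tree of $G[V_2]$ at a leaf, and repeatedly remove a minimal subtree consisting of a vertex and all its descendants and containing at least four ends of $T'$. Each removed subtree is a $1$-tile and contains at most seven such ends. As $|T'|\ge7g^2$, the claim follows.

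Arrange the tiles in a square array, and pair corresponding roots on facing sides of neighbouring tiles. Route these pairs through $V_1$. The result is a model of the $g\times g$ grid. ∎

Sections 4–6 prove Proposition 5. Fix $V$ and $s$, and write $F=F_s$.

## 4. A cluster has a splitting or a tile

A *splitting* of $W$ is a partition of $W$ into connected, pairwise adjacent sets, each incident with at most $d$ edges of $\delta(W)$. A connected set with at most $d$ boundary edges has a splitting with one part.

**Lemma 6.** *Let $W$ be $\alpha$-linked with $|\delta(W)|\le\lambda$, and let $X\subseteq\delta(W)$ have size $a$. Then $W$ has a splitting or contains an $s$-tile rooted in $X$.*

*Proof.* Put $h=L^{96}$ and $N=2^{10}s$.

**Step 1: a minor linked to $X$.** For each $e\in X$, attach to $G[W]$ a new leaf, called a *terminal*, at the end of $e$ in $W$. Identify the terminals with $X$. For $X'\subseteq X$, let $\kappa(X')$ be the minimum size of an edge cut separating $X'$ from $X\setminus X'$. Since $W$ is $\alpha$-linked and $\alpha\le1$,
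$$\kappa(X')\ge\alpha\min\{|X'|,|X\setminus X'|\}.$$
Let $J$ be an edge-minimal spanning subgraph with the same function $\kappa$.

Some set of at most $\operatorname{tw}(J)+1$ vertices leaves no component with more than $a/2$ terminals. Delete the edges incident with this set and apply the grouping fact. This gives $3(\operatorname{tw}(J)+1)\ge\alpha a/3$. By the choice of $c_2$ and Lemma 2, the graph $J-X$ contains a model of $K_h$ or of the $N\times N$ grid.

In the first case, let the *members* be the $m=h$ branch sets. In the second, let them be the $m=N$ rows, a row being the union of its branch sets. The members are disjoint and connected. Any edge cut with a whole member on each side has at least $m-1$ edges.

*Claim. Every terminal-free set $U$ containing a member has $|\delta_J(U)|\ge m/2$.*

Choose such a $U$ with $x=|\delta_J(U)|$ minimum and, subject to that, with $|U|$ minimum. Suppose $x<m/2$. No member is disjoint from $U$, and at most $x$ members contain an edge of $\delta_J(U)$. So more than $x$ members lie inside $U$. The graph $J[U]$ has an edge $e$, since otherwise a member inside $U$ would have at most $x$ boundary edges.

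By the minimality of $J$, the edge $e$ lies in a minimum cut $\delta_J(S)$ for some partition of the terminals. The sets $S\cup U$ and $S$ contain the same terminals, so $|\delta_J(S\cup U)|\ge|\delta_J(S)|$. Submodularity gives $|\delta_J(S\cap U)|\le x$. The same argument for the complement of $S$ gives $|\delta_J(U\setminus S)|\le x$.

Both $S\cap U$ and $U\setminus S$ are proper subsets of $U$, so neither contains a member. Hence every member inside $U$ contains an edge of $\delta_J(S\cap U)$. There are more than $x$ such members, a contradiction. This proves the claim.

Join one vertex of each member to a new sink. If fewer than $m/2$ edges separated the terminals from the sink, the sink side would contain a whole member, contrary to the claim. So there are $m/2$ edge-disjoint *access paths* from distinct terminals to distinct members. Each vertex of $J$ lies on at most two of them, since its degree is at most four when the sink edges are included.

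**Step 2: a clique gives a splitting.** Suppose the model is of $K_h$. Put $\rho=4\lambda/h=4d/L^5$, an even integer. Let $Y\subseteq X$ consist of the $h/2$ terminals at which access paths start.

By Lemma 3 and flow integrality, we can route one path in $G[W]$ from each edge of $\delta(W)$ to an edge of $Y$, with edge congestion at most $\rho/\alpha$, so that each edge of $Y$ receives at most $\rho/2$ paths. Append the access paths, without their terminal leaves. We obtain one walk for each edge of $\delta(W)$. At most $\rho/2$ walks end in any branch set, and each vertex lies on at most $3\rho/\alpha+\rho$ walks.

Process the walks one at a time. Stop each at its first vertex lying in a branch set where fewer than $\rho$ walks have been stopped so far. If it has no such vertex, stop it at its end. Call a branch set *full* if at least $\rho$ walks are eventually stopped in it. Then:

- at most $\lambda/\rho=h/4$ branch sets are full;
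- at most $3\rho/2$ walks are stopped in any branch set;
- a stopped walk meets non-full branch sets only at its last vertex.

Assign to each full branch set its own non-full branch set. Continue the walks stopped in the full set through that set and across an edge to the assigned one. Contract each non-full branch set to a sink. Every walk now ends at a sink, and every vertex, including every sink, lies on at most $4\rho/\alpha$ walks.

Apply (T4), weighting each vertex by its number of incident edges of $\delta(W)$. We get a partition of $W$ into connected sets of weight at most $4L\rho/\alpha=16d/L\le d$. Each contains a branch set of the clique, so they are pairwise adjacent. This is a splitting.

**Step 3: a grid gives a tile.** Suppose the model is a grid, with branch sets $B_{ij}$. Take $N/8$ access paths and process them in turn. Initially all rows and columns are unmarked.

Truncate the current path at its first vertex in a set $B_{ij}$ for which row $i$ or column $j$ is unmarked. The path *owns* row $i$ if that row is unmarked, and column $j$ otherwise. Then mark both. If the path has no such vertex, discard it.

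Discarded paths end in distinct marked rows, and each retained path marks at most one new row. So at least $N/16$ paths are retained. They meet only sets $B_{ij}$ whose row and column are both marked. At most $N/8$ rows and $N/8$ columns are marked. After transposing and reflecting the grid if necessary, some $u=N/64=16s$ retained paths own distinct rows and end in columns of index at most $N/2$.

Let $j_1<\dots<j_u<j^*$ be the first $u+1$ unmarked columns beyond $N/2$. At least $2s$ further unmarked columns follow $j^*$. Choose distinct unmarked rows $i_1,\dots,i_u$. Extend the $x$-th of our $u$ paths along its own row to column $j_x$, along that column to row $i_x$, and along that row until it reaches $B_{i_xj^*}$.

Let $Z$ be the union of the sets $B_{ij}$ with $j\ge j^*$ whose row or column is unmarked. The $u$ extended walks meet $Z$ only at their last vertices, and each vertex lies on at most four of them. Contract each $B_{i_xj^*}$ and delete the rest of $Z$. By Menger's theorem there are $u/4=4s$ disjoint paths from terminals to distinct contracted vertices, with interiors outside $Z$.

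The $4s$ rows so reached, together with $2s+1$ unmarked columns starting at $j^*$, give a model of the $4s\times(2s+1)$ grid inside $Z$. Add the paths, without their terminals, to the branch sets of its first column. Each of these branch sets is then incident with its own edge of $X$.

Number the rows of this grid $1,\dots,4s$ and its columns $0,\dots,2s$. Take the subgrid on rows $2s+1,\dots,3s$ and columns $1,\dots,s$. For $1\le j\le s$, connect its four sides to column $0$ as follows:

- from $(2s+j,1)$, go directly to column $0$;
- from $(2s+1,j)$, go to row $2s+1-j$ and then to column $0$;
- from $(3s,j)$, go to row $3s+j$ and then to column $0$;
- from $(2s+j,s)$, go to column $s+j$, then to row $s+1-j$, and then to column $0$.

These paths are disjoint outside the subgrid. Absorbing them into its branch sets gives an $s$-tile rooted in $X$. ∎

## 5. Clusters, and the rich case

Partition $V$ into $\alpha$-linked sets with at most $\lambda$ boundary edges each, called *clusters*, so that as few edges as possible join different clusters. Such partitions exist, since singletons qualify.

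For a union $U$ of clusters, let $\operatorname{vol}(U)$ be the sum of $|\delta(C)|$ over the clusters $C\subseteq U$. If $|\delta(U)|\le\lambda$, then by Lemma 4 and minimality, at most $|\delta(U)|/4$ edges join different clusters within $U$. Hence every union $U$ of clusters satisfies
$$|\delta(U)|\ge\min\{\lambda,\ \operatorname{vol}(U)/2\}. \tag{2}$$

A *patch* is a cluster with no splitting. Every patch has more than $d$ boundary edges. Form a multigraph $\Gamma$ from $G$ by contracting each cluster, and contracting $V(G)\setminus V$ to a vertex $o$. There are two cases.

- **Case A:** $\Gamma$ has $F$ edge-disjoint paths from $o$ to the set of patches.
- **Case B:** it does not.

We show here that **in Case A, $V$ is $s$-rich.** The first task is to concentrate the paths on few patches.

Let the paths end at $p_1,\dots,p_F$, with repetitions allowed, and put $z=d/2$. Note that $z$ divides $F$. By (2), no set of fewer than $z$ edges separates a patch from $o$. By (T7), $\Gamma$ has $z$ trees containing all patches, with each edge in at most two trees.

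For each tree, take a tour traversing each of its edges twice. List the indices $1,\dots,F$ in the order in which the tour first visits $p_1,\dots,p_F$, and cut the list into groups of $z$ consecutive indices. Over all trees there are $F$ groups.

Draw $F/z$ indices independently and uniformly. Each group contains a drawn index with probability at least $1-1/e$. So with probability at least $1/4$, at least half of the groups do. Fix such a draw, and let $\mathcal J$ be the set of patches of the drawn indices. Then $|\mathcal J|\le2F/d$.

For each group containing a drawn index, and each $i$ in that group, send $1/z$ units along the $i$-th path and then along the tour to the patch of that drawn index. Each of the $F$ paths carries at most one unit. Each step of each tour also carries at most one unit, because different groups use different segments of the tour.

This is a flow from $o$ to $\mathcal J$ of value between $F/2$ and $F$, with edge congestion at most $5$. Shorten its walks so that they meet $o$ only at the start and $\mathcal J$ only at the end.

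Now let $T'\subseteq T$ with $|T'|\ge F$. Apply Lemma 3 inside each cluster not in $\mathcal J$. This turns the flow into a flow in $G$ of congestion at most $5/\alpha$. Next apply Lemma 3 to the $1$-linked set $V$, so that the flow enters $V$ uniformly through $T'$. This adds at most $5$ to the congestion, which is then at most $10/\alpha$.

By flow integrality there are at least $\alpha F/20$ edge-disjoint paths that begin with an edge of $T'$, continue in $V$, and end on first reaching $\bigcup\mathcal J$. Their interiors are vertex-disjoint because $G$ is subcubic.

The patches of $\mathcal J$ that receive fewer than $a$ paths account for at most $2aF/d\le\alpha F/40$ paths. No patch receives more than $\lambda$. So at least $\alpha F/(40\lambda)\ge(g/s)^2$ patches receive at least $a$ paths each.

In each of these patches, Lemma 6 gives an $s$-tile rooted in the last edges of the paths. Add the interiors of the corresponding paths to the branch sets. This gives $(g/s)^2$ disjoint $s$-tiles rooted in $T'$, as required.

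## 6. The routable case

We show that **in Case B, some $2F$ edges of $T$ are routable in $V$.**

### 6.1 A weighted minor

By Menger's theorem, some union $U_0$ of clusters contains all patches and has $|\delta(U_0)|<F\le k/100$. Apply Lemma 4 in $\Gamma$ to the clusters outside $U_0$. Together with $U_0$, the resulting parts partition $V$, and at most $k/100+101k/400<k/3$ edges join different parts.

Since $V$ is $1$-linked, the grouping fact shows that some part $R$ is incident with more than $2k/3$ edges of $T$. This part is not $U_0$. Thus $R$ is $\alpha$-linked in $\Gamma$, and every cluster in $R$ has a splitting.

Fix these splittings and call their parts *pieces*. For a piece $v$ in a cluster $C$, put
$$\pi(v)=|\delta(v)\cap\delta(C)|,\qquad b(v)=|\delta(v)\cap\delta(R)|.$$
Merge any piece with $\pi(v)=0$ into another piece of its cluster. Then $1\le\pi(v)\le d$ and $b(v)\le\pi(v)$. Extend $\pi$ and $b$ additively to sets of pieces. The *mass* of a set is its $\pi$-value.

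Let $M$ be the graph of adjacencies between the pieces. It is a connected minor of $G[V]$. Give its edges the weights
$$\omega(uv)=\begin{cases}e(u,v)&\text{if $u,v$ lie in different clusters,}\\ \pi(u)\pi(v)/|\delta(C)|&\text{if $u,v$ lie in the same cluster $C$.}\end{cases}$$
The weighted degree of $v$ is at most $2\pi(v)$. Also $\pi(M)\le2^{L+1}$ and $b(M)>2k/3\ge2\lambda$. Write $\partial(X)$ for the total weight of the edges of $M$ leaving $X$, and put $\beta=L^{-4}$.

**Lemma 7.** *If $X\subseteq V(M)$ and $b(X)\le b(M)/2$, then*
$$\partial(X)\ge\beta\,b(X)\qquad\text{and}\qquad \partial(X)\ge\beta\min\{\lambda,\pi(X)\}.$$

*Proof.* Write $y=\partial(X)=y_1+y_2$, where $y_1$ is the contribution of edges within clusters. Let $U$ be the union of the clusters in which $X$ has more than half of the mass. A cluster whose minority side has mass $x$ contributes at least $x/2$ to $y_1$. Therefore
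$$\pi(X\triangle U)\le2y_1\qquad\text{and}\qquad e(U,R\setminus U)\le y_2+2y_1\le2y.$$

Both $b(U)$ and $b(R\setminus U)$ are at least $b(X)-2y$. As $R$ is $\alpha$-linked in $\Gamma$, we get $2y\ge\alpha(b(X)-2y)$, so $b(X)\le3y/\alpha$. Hence
$$|\delta(U)|=e(U,R\setminus U)+b(U)\le4y+b(X)\le4y/\alpha.$$
Since $\pi(U)=\operatorname{vol}(U)$, inequality (2) gives $\min\{\lambda,\pi(X)\}\le8y/\alpha+2y\le9y/\alpha$. Finally, $\beta\le\alpha/9$. ∎

### 6.2 Covering the minor by cliques

Put
$$t=L^{38},\qquad D=L^{46}d,\qquad D'=L^6D,\qquad \varepsilon=L^{-6}.$$
Note that $4tD\le\varepsilon\lambda$. A *core* is a family of $t$ disjoint, connected, pairwise adjacent subsets of $V(M)$, each of mass between $D$ and $2D$.

**Lemma 8.** *If $U\subseteq V(M)$ contains no core, then $\pi(U)\le(2/\beta)\,\partial(U)$.*

*Proof.* We first show that any $H_0\subseteq U$ with $\pi(H_0)>\lambda$ can be divided into two sets, each of mass at most $\frac34\pi(H_0)$, joined by edges of total weight at most $2\varepsilon\pi(H_0)$.

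Maintain a set $H$, initially $H_0$, and a list, initially empty. The list consists of disjoint, connected, pairwise adjacent subsets of $H_0\setminus H$. Each listed set is adjacent to $H$ and has mass in $[D,2D]$. There are always fewer than $t$ of them, since $U$ contains no core. We also maintain that the edges from $H$ to the unlisted vertices of $H_0\setminus H$ have total weight at most $\varepsilon\pi(H_0\setminus H)$.

While $\pi(H)>\frac34\pi(H_0)$, perform one of the following steps.

1. If some nonempty $X\subseteq H$ has $\pi(X)\le\pi(H)/2$ and $\omega(X,H\setminus X)\le\varepsilon\pi(X)$, remove $X$ from $H$.
2. Otherwise, the mass of a ball in $M[H]$ grows by a factor of at least $1+\varepsilon/2$ per unit of radius until it exceeds $\pi(H)/2$. So $M[H]$ is connected and has diameter $O(L/\varepsilon)=O(L^7)$. Join a vertex of $H$ by shortest paths in $M[H]$ to a neighbour of each listed set. This gives a connected set of mass $O(tL^7d)\le D$. Enlarge it within $H$, one adjacent vertex at a time, until its mass lies in $[D,2D]$. Move it from $H$ to the list.

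After either step, drop from the list all sets no longer adjacent to $H$. The invariants are preserved.

Each step removes at most half of the mass of $H$. So the process ends with $\frac38\pi(H_0)<\pi(H)\le\frac34\pi(H_0)$ and
$$\omega(H,H_0\setminus H)\le\varepsilon\pi(H_0)+4tD\le2\varepsilon\pi(H_0).$$

Now divide $U$ recursively in this way until all parts have mass at most $\lambda$. There are at most $3L$ levels, so the total weight cut is at most $6\varepsilon L\pi(U)$. Each final part $X$ has $b(X)\le\lambda\le b(M)/2$, so Lemma 7 gives $\beta\pi(X)\le\partial(X)$. Summing over the final parts,
$$\beta\pi(U)\le\partial(U)+12\varepsilon L\pi(U).$$
The lemma follows because $12\varepsilon L\le\beta/2$. ∎

**Lemma 9.** *$V(M)$ can be partitioned into connected sets of mass between $D$ and $D'$, called cells, and the cells can be grouped into blocks, each consisting of $t$ pairwise adjacent cells.*

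*Proof.* Take a maximal family of vertex-disjoint cores, and let $Z$ be the union of all their sets. Lemma 8 applies to every subset of $V(M)\setminus Z$. In particular $Z\neq\emptyset$. By the max-flow min-cut theorem, all vertices outside $Z$ can simultaneously send their masses to $Z$ with edge capacities $(2/\beta)\omega$.

Contract each set of each core to a sink. The flow paths containing any one vertex carry at most $2D+(2/\beta)\cdot4D\le10D/\beta$, counting a sink's own mass. By (T4), the sets of the cores extend to a partition of $V(M)$ into connected sets of mass at most $10LD/\beta\le D'$. These are the cells, and each core gives one block. ∎

### 6.3 Colouring the cells

Let $Q$ be the weighted graph obtained from $M$ by contracting the blocks. By Lemma 7, every cut of $Q$ has weight at least $x_0=\beta tD$.

Put $q=L^{13}$. Colour the cells independently and uniformly with the colours $0,\dots,q-1$. An edge between two cells *has colour $i$* if both cells do. We claim that the following hold with probability $1-o(1)$ as $L\to\infty$.

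- **(a)** Every block has a cell of every colour.
- **(b)** At least $k/(3q)$ edges of $T$ are incident with cells of colour $0$.
- **(c)** In every cut of $Q$, each colour has at least a $1/(4q^2)$ fraction of the weight.

Property (a) fails with probability at most $2^Lqe^{-t/q}$. Each cell meets at most $D'$ edges of $T$, so by Chernoff's bound (b) fails with probability at most $\exp(-k/(12qD'))$. This is $o(1)$ by (1).

For (c), fix a colour $i$ and a cut of weight $x$. Each cell has weighted degree at most $2D'$. First expose the colours on one side of the cut. Except with probability $\exp(-x/(16qD'))$, the cut edges whose end on that side has colour $i$ have weight at least $x/(2q)$. Then expose the other side. Except with probability $\exp(-x/(32q^2D'))$, weight at least $x/(4q^2)$ has colour $i$.

We have $x_0/(q^2D')=L^2$. Group the cuts by the integer $j$ with $jx_0\le x<(j+1)x_0$. By (T5), property (c) fails with probability at most
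$$q\sum_{j\ge1}2^{2L(j+1)}\cdot2e^{-jL^2/32}=o(1).$$

Fix a colouring satisfying (a)–(c). For $i\ge1$, let $J_i$ be the graph on the blocks in which two blocks are adjacent when an edge of colour $i$ joins them. The cells of colour $i$ in one block have a connected union. So these graphs are minors of $G[V]$ with pairwise disjoint models.

Let $(A,B)$ be a separation of $J_i$, and put $S=A\cap B$. Every edge of colour $i$ between $A\setminus S$ and $B$ meets a block of $S$. These edges therefore have weight at most $2tD'|S|$. By (c) and Lemma 7,
$$\min\{b(A\setminus S),b(B)\}\le8q^2tD'|S|/\beta.$$
Also $b(S)\le tD'|S|$. Define
$$\mu=\frac{\beta}{9q^2tD'}\,b=\frac{b}{9L^{120}d}.$$
Every block has $\mu\le1$, and every separation of every $J_i$ satisfies
$$\min\{\mu(A),\mu(B)\}\le|A\cap B|. \tag{3}$$

Call a block *eligible* if it has a cell of colour $0$ incident with an edge of $T$. In each eligible block, fix one such cell, its *anchor*, and one such edge.

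**Lemma 10.** *There is a set $X$ of at least $k/(54L^{133}d)$ eligible blocks such that, in every $J_i$, any two disjoint $p$-element subsets of $X$ are joined by at least $p/(4L)$ vertex-disjoint paths.*

*Proof.* Put each eligible block into $X$ independently, with probability equal to its $\mu$-value. By (b), the expected size of $X$ is at least $k/(27L^{133}d)$. By (1) and Chernoff's bound, $X$ has the stated size with probability $1-o(1)$.

Fix $i$ and a set $S$ of blocks, and consider the separations of $J_i$ whose two sides intersect in $S$. Call a side *light* if its $\mu$-value is at most $|S|$. Let $A_{i,S}$ be the union of all light sides.

We claim that $\mu(A_{i,S})\le3|S|$. This is trivial if $\mu(V(Q))\le3|S|$. Otherwise let $(A,B)$ and $(A',B')$ be such separations with $A$ and $A'$ light. Then $(A\cup A',B\cap B')$ is another one, and $\mu(B\cap B')>|S|$. So $A\cup A'$ is light by (3). Hence $A_{i,S}$ is itself light, which proves the claim.

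If $S=\emptyset$, then $X$ misses $A_{i,S}$. Otherwise Chernoff's bound gives
$$\Pr\big[\,|X\cap A_{i,S}|>4L|S|\,\big]\le2^{-4L|S|}.$$
There are at most $q2^{Lj}$ pairs $(i,S)$ with $|S|=j$. So with probability $1-o(1)$, every separation $(A,B)$ of every $J_i$ has a side containing at most $4L|A\cap B|$ blocks of $X$. Menger's theorem completes the proof. ∎

### 6.4 Routing

Given two disjoint subsets of $X$ of equal size, apply Lemma 10 in an unused nonzero colour, and match the ends of the paths. Repeat on the unmatched blocks with another unused colour. After $O(L^2)$ colours we have a perfect matching between the two subsets.

Each matching edge is represented by a connected union of cells of one nonzero colour, adjacent to the anchors of both its ends. These unions are disjoint from each other and from all anchors.

Since $q=L^{13}$, we may thus request $O(L^{10})$ perfect matchings, one after another. Their union $K$ is a multigraph on $X$. Vertex-disjoint paths in $K$ give vertex-disjoint paths in $G[V]$ between the corresponding edges of $T$.

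Let $\ell=CL^5$ for a sufficiently large integer constant $C$, and put $r=32(\ell+1)^2$. Choose disjoint sets $X_0,X_1,\dots,X_r\subseteq X$, each of size
$$\left\lfloor\frac{|X|}{r+1}\right\rfloor\ge\frac{k}{L^{144}d}\ge2F,$$
where we used (1). Put $Y=X_1\cup\dots\cup X_r$.

Request a matching between $X_0$ and each $X_j$ with $j\ge1$. Every vertex of $X_0$ then has $r$ neighbours in $Y$, and these neighbourhoods partition $Y$. Then play the game (T6) on $Y$. This makes $K[Y]$ a regular multigraph of degree $O(L^2)$ and edge expansion $\Omega(1)$.

By Cheeger's inequality, the lazy random walk on $K[Y]$ has spectral gap $\Omega(L^{-4})$. For $C$ large, all its $\ell$-step transition probabilities are therefore at least $1/(2|Y|)$.

Take any collection of disjoint pairs from $X_0$. Independently for each pair $p$, choose a uniform vertex $z_p\in Y$. For each of the two vertices of $p$, start at a uniformly chosen neighbour in $Y$ and take an $\ell$-step lazy walk conditioned to end at $z_p$. Let $W_p$ be the vertex set of the two walks. It is connected, is adjacent to both vertices of $p$, and has size at most $2(\ell+1)$.

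After averaging over $z_p$, each possible walk has at most twice its unconditioned probability. The starting distributions of all the walks sum to at most $1/r$ at each vertex, and the uniform measure is stationary. Hence, for every $y\in Y$,
$$\sum_p\Pr[y\in W_p]\le 2(\ell+1)/r.$$
It follows that, for every $p$,
$$\sum_{p'\ne p}\Pr[W_p\cap W_{p'}\ne\emptyset]\le4(\ell+1)^2/r=1/8 .$$
By (T8), the sets $W_p$ can be chosen pairwise disjoint.

So the edges of $T$ chosen for the blocks of $X_0$ are routable in $V$. This proves Proposition 5, and with it the existence statement of Theorem 1. ∎

## 7. The algorithm

Apart from the cited algorithms, the proof uses flow computations, sampling, and four choices that must be made efficient.

**Decomposition (Lemma 4).** An $O(L)$-approximation for sparsest cut [14] either finds an allowed split or certifies that the part is $\alpha$-linked, since $\eta/\alpha=L^2/16$.

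**The minimal graph $J$ (Lemma 6).** Start with all edges, and find a clique or grid model by Lemma 2. The extremal set $U$ in the claim can be found with one minimum-cut computation per member. If $|\delta_J(U)|<m/2$, the proof shows that $J[U]$ has an edge and that this edge lies in no minimum terminal cut. Delete it, which preserves $\kappa$, and repeat. Otherwise the access paths exist. So we find a splitting or a tile in expected polynomial time.

**The family of cores (Lemma 9).** Add cores one at a time until the required flow exists. If it does not exist, a minimum cut gives a set $U$, disjoint from the current cores, that violates the inequality of Lemma 8. Run the proof of that lemma on $U$; in step 1 it suffices to test balls. This produces either a new core or a final part violating the second inequality of Lemma 7.

**The clustering (Section 5).** For each side and scale, start with singleton clusters. Store splittings as they are found, including the trivial ones, and treat all other clusters as patches. In Section 3, use Cases A and B in place of "rich" and "not rich". Whenever Lemma 6 returns a splitting of a patch, store it and restart the construction.

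Inequality (2) is needed only for sets that we can compute. It is used directly for minimum cuts between $o$ and a patch. Through the rounding in Lemma 7, it is used for the final parts in Lemma 8 and for a minimum cut of $Q$. If it fails for one of these sets, Lemma 4 reclusters that set with fewer edges between clusters, and we restart.

For each side and scale there are at most $|E(G)|$ reclusterings, and at most $|V(G)|$ splittings are stored between two of them. So there are polynomially many restarts.

Once $G$ has been built, each remaining random stage succeeds with constant probability. Its output can be checked: the output is a minor model, a family of paths, or the multigraph $K$ with its model and transition probabilities. We repeat each stage until it succeeds, so the expected time is polynomial. The constructions (T1) and (T2) build $G$ with high probability.

Finally, try every possible value of $\tau$, impose a polynomial time limit, and return the largest verified grid model. This completes the proof of Theorem 1. ∎
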